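\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\title{The Pearcey process in a directed polymer at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adler, van Moerbeke and Wang found the Pearcey distribution in Brownian last-passage percolation and asked whether it survives at positive temperature. We study this question for the multi-path O'Connell--Yor polymer on $n$ levels, with two groups of drifts. (i) A Cauchy-type identity for Whittaker functions gives an exact multi-time formula for the interior curves of the polymer line ensemble. (ii) At every sufficiently low fixed temperature, with polymer length proportional to $n$, the labelled curves at the cusp converge in finite-dimensional distributions to the Pearcey process. (iii) In the original normalization, the temperature first affects the limit when the inverse temperature is of order $n^{3/4}$. The high-temperature range remains open.
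\end{abstract}

\section{Introduction}

The Pearcey process describes the point at which two groups of non-intersecting paths separate. It was found by Br\'ezin and Hikami \cite{BH} in the GUE with external source, and in its time-dependent form in \cite{TW,OR}. Adler, van Moerbeke and Wang \cite[Theorem 5]{AvMW} showed that it also arises in last-passage percolation. They take $n$ Brownian lines, half with drift $\sqrt n$ and half with drift $-\sqrt n$, and obtain the one-time Pearcey gap probabilities for the increments in $k$ of the $k$-path passage times. They then ask for such a statement for O'Connell's positive-temperature process \cite{OC}. In this paper we prove it, at several times and for general drifts, at all sufficiently low temperatures.

Pearcey limits are now known for asymmetric Brownian bridges \cite{AOvM}, correlated Wishart matrices \cite{HHN}, Wigner-type matrices \cite{EKS} and lozenge tilings of polygons \cite{HYZ}. These models are determinantal or are compared with determinantal ones. For polymers at positive temperature, the top curve is well understood \cite{BC,BCF}, and there are limit theorems for finitely many top curves \cite{AH}. Much less is known about curves of large index. Dauvergne and Syed \cite{DS} recently located the $k$th curve of the KPZ line ensemble to within $k^{3/4+\varepsilon}$. We know of no earlier fluctuation theorem at fixed temperature for curves of index proportional to $n$.

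\paragraph{The polymer line ensemble}
Let $B_1,\dots,B_n$ be independent Brownian motions with drifts $a_1,\dots,a_n$. The energy of an up-right path in $[0,t]\times\{1,\dots,n\}$ is the sum of the increments of the $B_i$ along it. Following \cite{OY,OC}, let
\[
 Z^\beta_k(t)=\int \exp\big(\beta\cdot\text{total energy}\big),\qquad Z_0^\beta=1 .
\]
The integral is over $k$-tuples of disjoint paths from $(0,1),\dots,(0,k)$ to $(t,n-k+1),\dots,(t,n)$, with Lebesgue measure on the $k(n-k)$ jump times. By Brownian scaling we may take $\beta=1$, and we put
\[
 X_k(t)=\log\big(Z^1_k(t)/Z^1_{k-1}(t)\big),\quad 1\le k\le n,\qquad X_0=+\infty,\quad X_{n+1}=-\infty .
\]
In this normalization low temperature means small drifts. The curves $X_k$ need not be ordered.

Let $\psi=\Gamma'/\Gamma$. Between two consecutive distinct drifts, the function $z\mapsto\sum_i\sgn(a_i-z)\psi''(|a_i-z|)$ has exactly one zero. Adding $c$ to all drifts adds $ct$ to all $X_k(t)$, so we may move this zero to the origin:
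\begin{equation}\label{cusp}
 \sum_i\sgn(a_i)\,\psi''(|a_i|)=0 .
\end{equation}
Let $m_0$ be the number of positive drifts, and define
\[
 x_c=\sum_i\sgn(a_i)\psi(|a_i|),\qquad t_c=\sum_i\psi'(|a_i|),\qquad L=\Big(\frac16\sum_i\psi'''(|a_i|)\Big)^{1/4},
\]
\[
 \cX^n_j(s)=\frac{X_{m_0+j}(t_c+L^2s)-x_c}{L}.
\]

\paragraph{The Pearcey process at positive temperature}
The Pearcey process is the determinantal process with extended kernel
\[
 K^P(s,x;s',y)=\frac1{(2\pi\ii)^2}\int dw\int_{\ii\R}dz\,
 \frac{e^{-z^4/4+s'z^2/2-yz}}{e^{-w^4/4+sw^2/2-xw}}\,\frac1{z-w}
 -\frac{\mathbf 1_{s'>s}}{\sqrt{2\pi(s'-s)}}\,e^{-\frac{(x-y)^2}{2(s'-s)}} ,
\]
where $w$ runs from $\pm e^{\ii\pi/4}\infty$ to $0$ and from $0$ to $\pm e^{-\ii\pi/4}\infty$. We give its points the labels $\dots>\cP_0(s)>\cP_1(s)>\cdots$ that they inherit from non-intersecting Brownian motions. The labelling is constructed in Section \ref{sec:ident}.

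\begin{thm}\label{main}
For every $\theta\in(0,1]$ there is $\kappa_0>0$ with the following property. Suppose that for each $n$ the drifts satisfy \eqref{cusp} and
\begin{equation}\label{size}
 \theta\kappa\le|a_i|\le\kappa\quad(1\le i\le n)\qquad\text{for some }\kappa=\kappa_n\le\kappa_0 .
\end{equation}
Then, as $n\to\infty$:
\begin{enumerate}
\item[(a)] $(\cX^n_j(s))_{j\in\Z,\,s\in\R}$ converges to $(\cP_j(s))_{j\in\Z,\,s\in\R}$ in finite-dimensional distributions.
\item[(b)] For distinct $s_1,\dots,s_d$ and finite unions $E_1,\dots,E_d$ of bounded intervals,
\[
 \Prob\big(\cX^n_j(s_r)\notin E_r\text{ for all $j$ and $r$}\big)\to\det(1-K^P)_{L^2(\bigcup_r\{s_r\}\times E_r)} .
\]
\end{enumerate}
Both statements remain true if the times are replaced by convergent sequences of times.
\end{thm}

The main case is that of fixed $\kappa$. For example, with $n/2$ drifts equal to each of $\pm\kappa$, the cusp occurs at $t_c=n\psi'(\kappa)$. This differs from the zero-temperature value $n/\kappa^2$ by an amount of order $n$, whereas the Pearcey window has width of order $\sqrt n$. Letting $\kappa\to0$ gives the following extension of \cite[Theorem 5]{AvMW}.

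\begin{cor}\label{cor}
Let $n$ be even, with $n/2$ drifts equal to each of $\pm\sqrt n$, and put $\nu_k=\beta^{-1}\log\big(Z_k^\beta(1)/Z_{k-1}^\beta(1)\big)$. If $\beta=\beta_n$ satisfies $n^{3/2}/\beta^2\to b\in[0,\infty)$, then
\[
 \big(n^{1/4}\nu_{n/2+j}\big)_{j\in\Z}\to\big(\cP_j(-\pi^2b/6)\big)_{j\in\Z}
\]
in finite-dimensional distributions.\footnote{The scale displayed in \cite[Theorem 5]{AvMW} has an extra factor $3$, which belongs to the Brownian bridge normalization used in its proof.}
\end{cor}

\begin{rmk}
We expect Theorem \ref{main} to hold for every fixed $\kappa>0$, but we do not prove this. Smallness of $\kappa$ keeps our contours away from poles of the Gamma function, and it lets the gain in Lemma \ref{lem:det} beat the loss in Lemma \ref{lem:Q}. We also do not settle the question in \cite{AvMW} about a continuum polymer and a stochastic heat equation for the Pearcey process.
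\end{rmk}

\paragraph{An identity for Whittaker functions}
Write $\tr x=\sum x_i$, $\tr x^2=\sum x_i^2$ and $\Gamma[x-y]=\prod_{i,j}\Gamma(x_i-y_j)$. The Whittaker functions are defined by $\Psi_\emptyset=1$ and
\begin{equation}\label{giv}
 \Psi_{(\lambda,c)}(x)=\int_{\R^{n-1}}V_c(x,y)\Psi_\lambda(y)\,dy,\qquad
 V_c(x,y)=\exp\Big(c(\tr x-\tr y)-\sum_{i<n}(e^{y_i-x_i}+e^{x_{i+1}-y_i})\Big).
\end{equation}
For $0\le m\le n$ split $x=(x',x'')\in\R^m\times\R^{n-m}$, and define the \emph{soft wall}
\[
 W_m(x;u)=\exp(-e^{u-x_m}-e^{x_{m+1}-u}),\qquad x_0=+\infty,\quad x_{n+1}=-\infty .
\]
It is a smooth version of the indicator of $\{x_m>u>x_{m+1}\}$.

\begin{thm}\label{ident}
Let $\lambda\in\mathbb C^n$, $\mu\in\mathbb C^m$ and $\nu\in\mathbb C^{n-m}$ satisfy $\Re\mu_j<\Re\lambda_i<\Re\nu_l$ for all $i,j,l$. Then, with absolute convergence,
\[
 \int_{\R^n}W_m(x;u)\,\Psi_{-\lambda}(x)\Psi_\mu(x')\Psi_\nu(x'')\,dx
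 =e^{u(\tr\mu+\tr\nu-\tr\lambda)}\,\frac{\Gamma[\lambda-\mu]\,\Gamma[\nu-\lambda]}{\Gamma[\nu-\mu]} .
\]
\end{thm}

\begin{rmk}
The cases $m=0,n$ are the Bump--Stade identity \cite{St}, which O'Connell used to study $X_1$. The general case was suggested by Koike's Cauchy identity for rational characters of $GL_n$ \cite{Ko}. It is related to the Mellin--Barnes recursion of \cite{KL}, but we have not found it in the literature. Our use of Cauchy determinants to turn Whittaker integrals into Fredholm-type series follows \cite{BCR}. Series with Gamma-type cross terms appear for two-point laws of a top curve in \cite{NZ} and \cite{Di}. The latter controls them, for the six-vertex model, under a smallness condition.
\end{rmk}

\subsection*{Outline of the paper}
In Section \ref{sec:exact} we apply Theorem \ref{ident} twice at each observation point and obtain an exact series. In Section \ref{sec:asym} we take its limit and prove Theorem \ref{main} and Corollary \ref{cor}. Theorem \ref{ident} is proved in Appendix \ref{app:A}, and the steepest-descent estimates in Appendix \ref{app:B}.

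\section{Joint distribution of the interior curves}\label{sec:exact}

\subsection{Transforms of a soft wall}

We use the following facts, for which see \cite[Section 2 and Theorem 3.1]{OC}. The function $\Psi_\lambda$ is entire and symmetric in $\lambda$. By \eqref{giv}, $|\Psi_\lambda(x)|\le\Psi_{\Re\lambda}(x)\le Ce^{C\|x\|}$, locally uniformly in $\Re\lambda$. The transform $\hat f(\lambda)=\int f\Psi_\lambda\,dx$ is an isometry from $L^2(\R^n)$ into $L^2(\ii\R^n,\varsigma_n\,d\lambda)$, where
\[
 \varsigma_n(\lambda)=\frac1{(2\pi\ii)^nn!}\prod_{i\ne j}\Gamma(\lambda_i-\lambda_j)^{-1}.
\]
Let $P_t$ be the Feynman--Kac semigroup of $\frac12\Delta-\sum_ie^{x_{i+1}-x_i}$. Its kernel is symmetric and bounded by the heat kernel, and $P_t\Psi_\lambda=e^{t\tr\lambda^2/2}\Psi_\lambda$. The process $X$ is Markov with transition density $e^{-t\tr a^2/2}P_t(x,y)\Psi_a(y)/\Psi_a(x)$. The density of $X(t)$ is
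\begin{equation}\label{entr}
 e^{-t\tr a^2/2}\Psi_a(x)\Theta_t(x),\qquad \Theta_t=\int_{\ii\R^n}\Psi_{-\lambda}\,e^{t\tr\lambda^2/2}\varsigma_n(\lambda)\,d\lambda .
\end{equation}

Let $P_t^{(m)}$ be the semigroup with the term $e^{x_{m+1}-x_m}$ removed, and put $\tilde f(\mu,\nu)=\int f(x)\Psi_\mu(x')\Psi_\nu(x'')\,dx$. Let $\mathcal S$ be the class of $f$ with $e^{c\|x\|}f\in L^2$ for all $c$. It is preserved by both semigroups and by multiplication by bounded functions. For $f\in\mathcal S$, both $\hat f$ and $\tilde f$ are entire, and they are bounded when the real parts of their arguments are bounded.

We have $\Theta_t\in\mathcal S$. Indeed $0\le\Theta_t\le C\Psi_0$, so $\int\Theta_t^2e^{c\|x\|}dx\le C\,\E e^{c\|X(t)\|}$ with zero drifts. This is finite because $\|X(t)\|\le C(1+\sup_{s\le t}\|B(s)\|)$. Since \eqref{entr} has mass one for every real $a$, we get $\hat\Theta_t(\lambda)=e^{t\tr\lambda^2/2}$.

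Put $g(z)=\log\Gamma(1+z)$ and $g(x,y)=\sum_{i,j}g(x_i-y_j)$. We identify a vector with the sum of point masses at its entries, and extend $g(\cdot,\cdot)$ bilinearly to signed measures. Let $\Delta(x)=\prod_{i<j}(x_i-x_j)$.

Given $\chi\in\{\pm1\}^n$ and $\sigma\in\mathbb C^n$, let $\mu$ and $\nu$ list the $\sigma_i$ with $\chi_i=+1$ and $\chi_i=-1$ respectively. Let $\Delta_\chi(\sigma)$ be the polynomial $\Delta(\sigma)/\prod(\mu_i-\nu_j)$. Finally write
\[
 d^\chi_xy=\prod_i\frac{\chi_i\,dy_i}{2\pi\ii\,(y_i-x_i)},
\]
where $y_i$ runs up a vertical line with $\chi_i\Re(y_i-x_i)>0$.

\begin{lem}\label{lem:wall}
Let $W=W_m(\cdot\,;u)$ and $\varepsilon>0$. Let all variables lie in the strip $|\Re z|<1/4$, and let $\chi$ denote sign vectors with $m$ plus signs.
\begin{enumerate}
\item[(a)] If $f\in P^{(m)}_\varepsilon\mathcal S$, then
\[
 \Delta(\lambda)\widehat{Wf}(\lambda)=\sum_\chi\int\Delta_\chi(\sigma)\tilde f(\mu,\nu)\,
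 e^{u(\tr\lambda-\tr\sigma)+g(\mu,\lambda)+g(\lambda,\nu)-g(\mu,\nu)-g(\mu,\mu)-g(\nu,\nu)}\,d^\chi_\lambda\sigma .
\]
\item[(b)] If $f\in P_\varepsilon\mathcal S$, then for each $\chi$
\[
 \Delta_\chi(\sigma)\widetilde{Wf}(\mu,\nu)=\int\Delta(\lambda)\hat f(\lambda)\,
 e^{u(\tr\sigma-\tr\lambda)+g(\lambda,\mu)+g(\nu,\lambda)-g(\nu,\mu)-g(\lambda,\lambda)}\,d^\chi_\sigma\lambda .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The relevant transform of $f$ has Gaussian decay in imaginary directions, and all Gamma factors grow at most exponentially. This justifies Plancherel inversion and the contour shifts below.

For (b), relabelling reduces us to $\sigma=(\mu,\nu)$. First let $\Re\mu<0<\Re\nu$. Insert $f=\int_{\ii\R^n}\hat f\,\Psi_{-\lambda}\varsigma_n\,d\lambda$ into $\widetilde{Wf}$ and integrate over $x$ by Theorem \ref{ident}. Write each $\Gamma(z)$ as $e^{g(z)}/z$. By Cauchy's determinant formula, the rational factors combine to
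\[
 \frac{(-1)^{\binom n2}\Delta(\lambda)^2\prod(\nu_j-\mu_i)}{\prod(\lambda_i-\mu_j)\prod(\nu_j-\lambda_i)}
 =\frac{(-1)^{n-m}\Delta(\lambda)}{\Delta(\mu)\Delta(\nu)}\det\Big[\frac1{\lambda_i-\sigma_j}\Big].
\]
By antisymmetry in $\lambda$, we may replace the determinant by $n!$ times its diagonal term. This gives (b) in the initial range. The only pole of the new integrand in $\lambda_i$ is at $\sigma_i$. So both sides continue analytically to the whole strip, each line moving with its $\sigma_i$.

For (a), invert $\tilde f$, shift the contours to $\Re\nu<\Re\lambda<\Re\mu$, and apply Theorem \ref{ident} to $(-\lambda,-\mu,-\nu)$. With $\sigma=(\mu,\nu)$, the rational factors are now
\[
 \frac{(-1)^{\binom m2+\binom{n-m}2}\Delta(\mu)^2\Delta(\nu)^2\prod(\mu_i-\nu_j)}{\prod(\mu_j-\lambda_i)\prod(\lambda_i-\nu_j)}
 =\frac{(-1)^{n-m}\Delta(\mu)\Delta(\nu)}{\Delta(\lambda)}\det\Big[\frac1{\sigma_i-\lambda_j}\Big].
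\]
Expand the determinant and group the permutations by the set of $\lambda_j$ paired with $\mu$. Each group consists of $m!(n-m)!$ equal terms, and the sign of its shuffle turns $\Delta(\mu)\Delta(\nu)$ into $\Delta_\chi(\sigma)$.
\end{proof}

\subsection{Contour integral formula}

Assume \eqref{cusp} and \eqref{size} with $\kappa\le1/20$. Let $b$ range over the numbers $\sgn(a_i)(|a_i|+d)$ with $1\le i\le n$ and $d=0,1,2,\dots$. Then
\begin{equation}\label{sums}
 \sum b^{-2}=t_c,\qquad\sum b^{-3}=0,\qquad\sum b^{-4}=L^4,\qquad n\kappa^{-4}\le L^4\le2\sum_ia_i^{-4}\le2n(\theta\kappa)^{-4}.
\end{equation}
By the Weierstrass product, with $\phi(\zeta)=\log(1-\zeta)+\zeta+\zeta^2/2$,
\begin{equation}\label{F}
 F(z):=\frac{t_cz^2}2-x_cz-\sum_i\log\frac{\Gamma(|a_i|-\sgn(a_i)z)}{\Gamma(|a_i|)}=\sum_b\phi(z/b).
\end{equation}
Our observables are the squared walls
\[
 \cW(j,s,\xi)=\exp\big(-2e^{L(\xi-\cX^n_j(s))}-2e^{L(\cX^n_{j+1}(s)-\xi)}\big).
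\]
Fix $R\ge1$, times $s_1\ge\dots\ge s_R$ and levels $\xi_1,\dots,\xi_R$, and put $s_{R+1}=0$. Let $\eta\in(0,\theta/4]$, to be chosen later. For $1\le k\le n$ let $\cC_k^\pm$ be the positively oriented boundary of the trapezoid
\[
 \{w:\ |\arg(\pm w)|\le\pi/6,\ \ \eta k^{1/4}\le\pm\Re w\le4\kappa L\}.
\]
By \eqref{sums}, these two contours together enclose all the points $La_i$.

A \emph{type} is a tuple $(\ell^*,\chi^0,\dots,\chi^R)\in\{1,\dots,2R\}\times\{\pm1\}^{R+1}$ with $\chi^{\lceil\ell/2\rceil}=\chi^0$ for $1\le\ell<\ell^*$. A \emph{chain} of this type is a sequence $(z^0,\dots,z^{2R})$ such that
\[
 z^0=\dots=z^{\ell^*-1}=w\in\cC_k^{\chi^0},\qquad
 \Re z^\ell=\frac\eta{4R}\sum_{\ell^*<l\le\ell}\chi^{\lceil l/2\rceil}\quad(\ell\ge\ell^*).
\]
We call the $z^\ell$ with $\ell\ge\ell^*$ \emph{line variables}. They run upwards and satisfy $|\Re z^\ell|\le\eta/2$.

Given $k$ chains of types $(\ell_i,\chi_i^0,\dots,\chi^R_i)$, write $z_i=z_i^{2R}$ and define
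\begin{gather*}
 M^\ell=\sum_i\delta_{z_i^\ell/L},\qquad M^{2R+1}=M^0,\qquad\rho_\ell=M^\ell-M^{\ell-1},\\
 S^0=\sum_i\chi_i^0\delta_{w_i/L},\qquad S^r=\sum_i\chi_i^r\delta_{z_i^{2r-1}/L}.
\end{gather*}
With $g_\pm(z)=(g(z)\pm g(-z))/2$, put
\begin{align}
 Q&=-\frac12\sum_{\ell=1}^{2R+1}g(\rho_\ell,\rho_\ell)+\sum_{r=1}^Rg_-(M^{2r}-M^{2r-2},S^r-S^0),\label{Q}\\
 \mathcal E_i&=\sum_{r=1}^R\Big[\frac{s_r-s_{r+1}}2\big((z_i^{2r})^2-w_i^2\big)+\xi_r(z_i^{2r-2}-z_i^{2r})\Big].\notag
\end{align}

\begin{prop}\label{prop:series}
For large $n$ and $0\le m_0+j_r\le n$, we have $\E\prod_{r=1}^R\cW(j_r,s_r,\xi_r)=\sum_{k=0}^nT_k(\mathbf j)$. Here $T_0(\mathbf j)=\mathbf 1_{\mathbf j=0}$ and
\begin{equation}\label{Tk}
 T_k(\mathbf j)=\frac1{k!}\sum\int\det\Big[\frac1{z_i-w_{i'}}\Big]_{i,i'=1}^k e^{Q}
 \prod_{i=1}^k\Bigg(e^{F(z_i/L)-F(w_i/L)+\mathcal E_i}\,\frac{dw_i}{2\pi\ii}\prod_{\ell=\ell_i}^{2R}\frac{\chi_i^{\lceil\ell/2\rceil}dz_i^\ell}{2\pi\ii\,(z_i^\ell-z_i^{\ell-1})}\Bigg),
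\end{equation}
the sum being over $k$-tuples of types with $\sum_i(\chi_i^r-\chi_i^0)=2j_r$ for all $r$.
\end{prop}

\begin{proof}
We work with unscaled variables and substitute $z\mapsto z/L$ at the end. Put $t_r=t_c+L^2s_r$, $u_r=x_c+L\xi_r$, $m_r=m_0+j_r$ and $W_r=W_{m_r}(\cdot\,;u_r)$. Let $\tau_r=t_r-t_{r+1}$ for $r<R$, and $\tau_R=t_R$. By the Markov property and strong continuity of the semigroups, the expectation is the limit as $\varepsilon\downarrow0$ of
\[
 \Phi^\varepsilon=e^{-(t_1+2R\varepsilon)\tr a^2/2}\int\Psi_a\,\big[W_1P^{(m_1)}_\varepsilon W_1\big]P_{\tau_1+\varepsilon}\big[W_2P^{(m_2)}_\varepsilon W_2\big]\cdots\big[W_RP^{(m_R)}_\varepsilon W_R\big]P_\varepsilon\Theta_{t_R}\,dx .
\]
Suppose first that the $a_i$ are distinct. Apply parts (a) and (b) of Lemma \ref{lem:wall} alternately, starting from $z^0=a$. This gives the absolutely convergent integral
\[
 \Phi^\varepsilon=\sum_{\chi^1,\dots,\chi^R}\int\frac{\Delta(z^{2R})}{\Delta(a)}\,e^{\mathcal Q+\sum_i\mathcal G_i}\prod_{\ell=1}^{2R}d^{\chi^{\lceil\ell/2\rceil}}_{z^{\ell-1}}z^\ell ,
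\]
where $\chi^r$ has $m_r$ plus signs and splits $z^{2r-1}$ into $\mu^r$ and $\nu^r$, and
\begin{align*}
 \mathcal G_i&=\sum_r\Big[\frac{\tau_r}2\big((z_i^{2r})^2-a_i^2\big)+u_r(z_i^{2r-2}-z_i^{2r})\Big]+\frac\varepsilon2\sum_{\ell=1}^{2R}\big((z_i^\ell)^2-a_i^2\big),\\
 \mathcal Q&=\sum_r\Big[g_+(z^{2r-2}+z^{2r},z^{2r-1})-g(z^{2r-1},z^{2r-1})-g(z^{2r},z^{2r})+g_-(z^{2r}-z^{2r-2},\mu^r-\nu^r)\Big].
\end{align*}
In $\mathcal Q$, sums and differences of vectors are taken as measures.

For each $i$, move the line of $z_i^1$ to the imaginary axis, with the later lines of the same index following it. The pole at $a_i$ is crossed exactly when $\chi_i^1=\sgn a_i$, and it then contributes the evaluation at $z_i^1=a_i$ with coefficient $1$. In that residue term, repeat the step with $z_i^2$, and so on. Thus each index $i$ either remains at $a_i$ throughout, in which case $\mathcal G_i=0$, or becomes a chain with $w_i=a_i$ and $\chi_i^0=\sgn a_i$.

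Let $J$ be the set of indices that become chains. The condition on the number of plus signs becomes $\sum_J(\chi_i^r-\chi_i^0)=2j_r$. With $\Pi(z)=\prod_i(z-a_i)$, Cauchy's formula gives
\[
 \frac{\Delta(z^{2R})}{\Delta(a)}=\det\Big[\frac1{z_i-a_{i'}}\Big]_{i,i'\in J}\ \prod_{i\in J}\frac{\Pi(z_i)}{\Pi'(a_i)} .
\]

Let $a^\pm$ list the positive and the negative drifts, and put $\alpha=M^{2R}-M^0=-\rho_{2R+1}$. As measures, $z^\ell=a+M^\ell-M^0$ and $\mu^r-\nu^r=a^+-a^-+S^r-S^0$. Completing squares and telescoping, we find that the $g_+$ part of $\mathcal Q$ is
\[
 -\tfrac12\sum_{\ell\le2R}g(\rho_\ell,\rho_\ell)+\tfrac12g(a,a)-\tfrac12g(a+\alpha,a+\alpha).
\]
The $g_-$ part is the second sum in \eqref{Q} plus $g_-(\alpha,a^+-a^-)$. Hence
\[
 \mathcal Q=Q-g(a^+,\alpha)-g(\alpha,a^-).
\]
The last two terms factor over the chains, and by \eqref{F}
\[
 \Pi(z)\,e^{-g(a^+,z)-g(z,a^-)+t_cz^2/2-x_cz}=\text{const}\cdot e^{F(z)} .
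\]
The sum over $|J|=k$ with weights $\prod1/\Pi'(a_i)$ is the residue expansion of $\frac1{k!}\oint\prod\frac{dw_i}{2\pi\ii\,\Pi(w_i)}$, because the determinant vanishes when two $w_i$ coincide.

We have obtained \eqref{Tk} with the extra factors $\exp\big(\frac\varepsilon2\sum_\ell((z_i^\ell)^2-w_i^2)\big)$. By continuity in $a$, this formula also holds for repeated drifts. The extra factors are bounded for $\varepsilon\le1$. The proof of Proposition \ref{prop:limit} bounds the integrand of \eqref{Tk} by an integrable function, so we may let $\varepsilon\downarrow0$.
\end{proof}

\section{Asymptotic Pearcey process}\label{sec:asym}

\subsection{Convergence of the series}

If $Q$ were absent, the terms \eqref{Tk} would be those of a free-fermion model. Since $Q$ couples all pairs of chains, it can be of order $k^2$, and Hadamard's inequality is not enough. We need three estimates. The first is proved in Appendix \ref{app:B}.

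\begin{lem}\label{lem:F}
As $n\to\infty$, $F(z/L)\to-z^4/4$ locally uniformly. There are positive constants $c,C$ and $c_1\le1/2$, depending only on $\theta$, such that for large $n$
\begin{align*}
 \Re F(z/L)&\le C-c\min(|z|^4,\sqrt n\,|z|^2)&&\text{if }|\Re z|\le1,\\
 \Re F(w/L)&\ge c_1|w|^4-2\eta^4k&&\text{if }w\in\cC_k^\pm,\ k\le n .
\end{align*}
\end{lem}

\begin{lem}\label{lem:Q}
On the contours, $\Re Q\le(C_1\kappa+C_R/L)k^2$. The constant $C_1$ is absolute, and $C_R$ depends only on $R$.
\end{lem}

\begin{proof}
Divide all variables by $L$. Then $|w_i|\le5\kappa$, and the line variables satisfy $|\Re z|\le1/L$. Constants not written $C_R$ are absolute. Let $k_\ell=\#\{i:\ell_i=\ell\}$ for $\ell\le2R$, and $k_{2R+1}=k$, so that $\sum k_\ell^2\le2k^2$. We use Malmst\'en's formula
\[
 g(z)=-\gamma z+\int_0^\infty(e^{-vz}-1+vz)\,\fm(dv),\qquad\fm(dv)=\frac{dv}{v(e^v-1)},
\]
where $\gamma$ is Euler's constant.

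\emph{The first sum in \eqref{Q}.} For a signed measure $\rho$ of total mass zero, put
\[
 \hat\rho(v)=\int e^{vz}\rho(dz),\qquad A(v)=\int e^{\ii v\Im z}\rho(dz),\qquad\|\rho\|^2=\int|A|^2\,d\fm .
\]
Then $g(\rho,\rho)=\int\hat\rho(v)\hat\rho(-v)\,\fm(dv)$ and $A(-v)=\overline{A(v)}$. For $\rho=\rho_\ell$, the chains with $\ell_i>\ell$ cancel. Therefore
\[
 |\hat\rho(\pm v)-A(\pm v)|\le p_\ell\,ve^{v/4},\qquad p_\ell=5\kappa k_\ell+2k/L .
\]
Since $\int v^2e^{v/2}\,d\fm<\infty$, we obtain
\begin{equation}\label{even}
 \Re g(\rho_\ell,\rho_\ell)\ge\tfrac12\|\rho_\ell\|^2-Cp_\ell^2 .
\end{equation}

\emph{The second sum in \eqref{Q}.} Let $\omega=\Re g_-$ and
\[
 q(y)=\Re\psi(1+\ii y)+\gamma=\int v(1-\cos vy)\,\fm(dv)\ge0 .
\]
The function $q$ is Lipschitz, $q(0)=0$, and $q(y-y')\le2q(y)+2q(y')$. The function $\omega$ vanishes on $\ii\R$. Since $\psi'$ is bounded on $\Re z\ge1/2$, we have $\partial_x\omega(x+\ii y)=q(y)+O(1)$ for $|x|\le1/2$.

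Put $\Lambda_\ell=\int q(\Im z)\,M^\ell(dz)$. By Cauchy--Schwarz and $\int v^2\,d\fm=\pi^2/6$,
\begin{equation}\label{Lam}
 0\le\Lambda_0=\Lambda_{2R+1}\le Ck,\qquad|\Lambda_\ell-\Lambda_{\ell-1}|\le2\|\rho_\ell\| .
\end{equation}
Hence, projecting every line variable onto $\ii\R$ changes the real part of the second sum by at most $C_RL^{-1}k\,(k+\sum_\ell\|\rho_\ell\|)$. After this projection, pairs of line variables contribute nothing. Moreover, for every variable $z$ and every $i$,
\[
 \omega(z-w_i)=-\Re w_i\cdot q(\Im z)+O(\kappa).
\]
There remain three kinds of terms.

First, the terms with $-S^0$ telescope to $-\omega(M^{2R}-M^0,S^0)$. By \eqref{Lam} this is at most $10\kappa k\|\rho_{2R+1}\|+O(\kappa k^2)$.

Second, $S^r$ has the atom $\chi_i^0\delta_{w_i}$ for $r\le\lfloor\ell_i/2\rfloor$. For fixed $i$, these terms telescope to
\[
 \chi_i^0\,\omega(M^{2\lfloor\ell_i/2\rfloor}-M^0,\delta_{w_i})=-|\Re w_i|\,\Lambda_{2\lfloor\ell_i/2\rfloor}+O(\kappa k).
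\]

Third, the atoms of $S^r$ on $\ii\R$ interact with the atoms $-\delta_{w_i}$ of $M^{2r}-M^{2r-2}$, which occur for $\lceil\ell_i/2\rceil=r$. Since $q\ge0$, for fixed $i$ this contributes at most $|\Re w_i|\,\Lambda_{2\lceil\ell_i/2\rceil-1}+O(\kappa k)$.

The two indices of $\Lambda$ in the second and third terms are $\ell_i-1$ and $\ell_i$, in some order. By \eqref{Lam}, these two terms add up to at most $10\kappa\|\rho_{\ell_i}\|+O(\kappa k)$. Together with \eqref{even}, this gives
\[
 \Re Q\le\sum_{\ell=1}^{2R+1}\Big[-\tfrac14\|\rho_\ell\|^2+\Big(10\kappa k_\ell+\frac{C_Rk}L\Big)\|\rho_\ell\|+Cp_\ell^2\Big]+C\kappa k^2+\frac{C_Rk^2}L .
\]
Maximizing over each $\|\rho_\ell\|$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:det}
There is $C=C(\eta)$ such that, on the contours,
\[
 \Big|\det\Big[\frac1{z_i-w_{i'}}\Big]\Big|\prod_ie^{-c_1|w_i|^4/2}\le k!\,C^k\exp\Big(-\min\Big(\frac{c_1}4,\frac\eta{2048}\Big)k^2\Big).
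\]
\end{lem}

\begin{proof}
All entries are bounded by $2/\eta$. If at least half of the $w_i$ have $|\Re w_i|>k^{1/4}$, the claim follows at once. Otherwise, up to reflection, some $N\ge k/4$ of them satisfy $\eta k^{1/4}\le\Re w_i\le k^{1/4}$. Consider an $N\times N$ minor in the corresponding columns.

Put $w'=w-3\eta/4$ and $z'=3\eta/4-z$. Then $\Re w'\ge\Re w/4$, $\Re z'\ge\eta/4$, and $\frac1{w-z}=\int_0^\infty e^{-w'x}e^{-z'x}dx$. The squared modulus of the minor is at most the product of the two Gram determinants. We bound the one for $z'$ by the product of its diagonal entries, and evaluate the one for $w'$ by Cauchy's formula. This gives the bound
\[
 C^N\prod_{i<j}\Big|\frac{w_i'-w_j'}{w_i'+\overline{w_j'}}\Big|^2
 =C^N\prod_{i<j}\Big(1-\frac{4\,\Re w_i'\,\Re w_j'}{|w_i'+\overline{w_j'}|^2}\Big)\le C^N\Big(1-\frac\eta{32}\Big)^{\binom N2}.
\]
The last step uses $|w'|\le\sqrt2\,\Re w$ and $\eta\le\Re w_i/\Re w_j\le1/\eta$. So the minor has modulus at most $C^Ne^{-\eta N^2/128}$. Laplace expansion along these $N$ columns finishes the proof.
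\end{proof}

We now fix the constants. Choose $\eta\le\theta/4$ so small that $\eta/2048\le c_1/4$ and $2\eta^4\le c_2:=\eta/4096$. Then set
\[
 \kappa_0=\min\big(1/20,\ c_2/(2C_1)\big).
\]
Neither $\eta$ nor $\kappa_0$ depends on $R$.

\begin{prop}\label{prop:limit}
Under the hypotheses of Theorem \ref{main}, if $(\mathbf s^n,\boldsymbol\xi^n)\to(\mathbf s,\boldsymbol\xi)$, then
\[
 \sum_{\mathbf j\in\Z^R}\Big|\E\prod_{r=1}^R\cW(j_r,s^n_r,\xi^n_r)-p_{\mathbf s,\boldsymbol\xi}(\mathbf j)\Big|\to0 ,
\]
where the expectation is read as $0$ for labels out of range. The limit $p$ does not depend on the drifts, and it is continuous in $(\mathbf s,\boldsymbol\xi)$ with values in $\ell^1(\Z^R)$.
\end{prop}

\begin{proof}
By relabelling along subsequences, we may assume that the times are ordered. Since $s_r\ge s_{r+1}$ for $r<R$, we have $\Re\mathcal E_i\le C(1+|w_i|^2+|z_i|^2)$. For large $n$ we also have $C_R/L\le c_2/4$. By Lemmas \ref{lem:F}--\ref{lem:det}, the integrand of \eqref{Tk}, including the factor $1/k!$, is then bounded by
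\[
 C^ke^{-c_2k^2/4}\prod_{i=1}^k\frac{e^{-|w_i|^2-|z_i|^2}}{\prod_{\ell\ge\ell_i}|z_i^\ell-z_i^{\ell-1}|} .
\]
Each factor $1/|z^\ell-z^{\ell-1}|$ is at most $C/(1+|\Im z^\ell-\Im z^{\ell-1}|)$. The function $1/(1+|y|)$ lies in $L^p$ for all $p\in(1,\infty]$, so its convolution powers are bounded, by Young's inequality. Thus the integral over the intermediate variables of a chain is bounded uniformly in $w_i$ and $z_i$. There are at most $C^k$ tuples of types, so
\[
 \sum_{\mathbf j}|T_k(\mathbf j)|\le C^ke^{-c_2k^2/4}\qquad\text{uniformly for large }n .
\]
For fixed $k$ and fixed variables, $Q\to0$ and $F(z/L)\to-z^4/4$. The outer sides of $\cC_k^\pm$ recede to infinity, since $\kappa L\ge n^{1/4}$. Dominated convergence now proves the proposition. The limit $p$ is the series with $Q=0$ and $-z^4/4$ in place of $F(z/L)$, taken over the unbounded contours.
\end{proof}

\subsection{Identification of the limit}\label{sec:ident}

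Let $n$ be even. Let $Y_1+\dots+Y_k$ be the $k$-path last-passage time across $n$ Brownian lines, half with drift $1$ and half with drift $-1$. Then $Y$ is the system of non-colliding Brownian motions with these drifts, started from the origin \cite{BBO}. Put
\[
 \cY^n_j(s)=n^{-1/4}\,Y_{n/2+j}(n+\sqrt n\,s).
\]
Time inversion turns $Y$ into the Brownian bridges of Tracy and Widom. Their theorem \cite[Section III]{TW} says that the rescaled extended kernel converges locally uniformly to $K^P$. It follows that the unlabelled point processes $\{\cY^n_j(s_r^n)\}_j$ converge jointly to the Pearcey process, for the sequences $s_r^n\to s_r$ produced by the time change.

\begin{lem}\label{lem:label}
The process $\cY^n$ converges in finite-dimensional distributions to a real-valued process $\cP$. Its points are strictly ordered and form the Pearcey process, and
\begin{equation}\label{p}
 p_{\mathbf s,\boldsymbol\xi}(\mathbf j)=\Prob\big(\cP_{j_r}(s_r)>\xi_r>\cP_{j_r+1}(s_r)\text{ for all }r\big).
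\end{equation}
\end{lem}

\begin{proof}
Consider the polymer with $n/2$ drifts equal to each of $\pm\kappa$. For fixed $n$, as $\kappa\to0$, we have $\kappa^2t_c\to n$ and $\kappa L\to n^{1/4}$. By Brownian scaling and Laplace's method, $\cX^n\to\cY^n$ in law, and the walls become indicators. Apply Proposition \ref{prop:limit} with $\kappa_n\to0$ sufficiently fast. We obtain
\[
 \Prob\big(\cY^n_{j_r}(s^n_r)>\xi^n_r>\cY^n_{j_r+1}(s^n_r)\text{ for all }r\big)\to p_{\mathbf s,\boldsymbol\xi}(\mathbf j)\quad\text{in }\ell^1(\Z^R).
\]
The left side is the joint law of the numbers of points above the levels $\xi_r^n$, each reduced by $n/2$. These counting variables therefore converge in law, and the limit is continuous in the levels. Equivalently, $\cY^n$ converges in finite-dimensional distributions to an ordered process $\cP$ with values in $[-\infty,\infty]$ and no atoms in $\R$, and \eqref{p} holds. By the theorem of Tracy and Widom, the finite values of $\cP$ form the Pearcey process. In particular they are distinct at each time.

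It remains to exclude infinite values. On $y_1>\dots>y_n$, the density of $Y(t)$ is proportional to $\Delta(y)e^{-\|y\|^2/2t}$ times the integral of the exponential of a linear form over the Gelfand--Tsetlin polytope of $y$. By Pr\'ekopa's theorem \cite{Pr}, this density and its marginals are log-concave. A log-concave law that gives mass at least $c$ to $[-M,M]$ has exponential tails with constants depending only on $c$ and $M$. So each $\cP_j(s)$ is either almost surely finite or almost surely infinite.

Suppose that $\Prob(\cP_j(s)=+\infty)>0$. Then $\cP_i(s)$ is almost surely infinite for all $i\le j$. By the symmetry $(\cP_i)\overset d=(-\cP_{1-i})$, the same holds for all $i\ge1-j$. The Pearcey process at time $s$ would then have a bounded number of points. This is false, since its mean number of points in $(-M,M)$ grows like $M^{4/3}$ \cite{DXZ}. The value $-\infty$ is excluded by symmetry.
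\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{prop:limit} allows convergent sequences of times, so we suppress them in the notation.

(a) Fix a finite set $I$ of pairs $(j,s)$, and let $\cX^n_I,\cP_I\in\R^I$ be the corresponding vectors. For a box $D=\prod_I[\xi^-_{j,s},\xi^+_{j,s}]$, let $A_D$ be the event that
\[
 \cP_{j-1}(s)>\xi^+_{j,s}>\cP_j(s)>\xi^-_{j,s}>\cP_{j+1}(s)\qquad\text{for all }(j,s)\in I .
\]
By Proposition \ref{prop:limit} and \eqref{p},
\[
 \E\prod_I\cW(j-1,s,\xi^+_{j,s})\,\cW(j,s,\xi^-_{j,s})\to\Prob(A_D).
\]
The product is at most $1$. It is at most $\exp(-2e^{\varepsilon L})$ unless $\cX^n_I$ is within $\varepsilon$ of $D$ in each coordinate. Thus $\liminf\Prob(\cX_I^n\in O)\ge\Prob(A_D)$ for every open set $O\supset D$.

Now let $O$ be any open set. The points of $\cP$ are finite, strictly ordered and have no atoms. So we can choose finitely many small disjoint closed boxes $D\subset O$ with $\sum_D\Prob(A_D)$ arbitrarily close to $\Prob(\cP_I\in O)$. These boxes have disjoint open neighbourhoods in $O$. Hence $\liminf\Prob(\cX^n_I\in O)\ge\Prob(\cP_I\in O)$, which proves (a).

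(b) Since the curves are not ordered, we must show that curves with distant labels stay out of the window. Suppose that $\cX^n_i(s)<\xi$ for some $i\le-J$. As $X_0=+\infty$, there is $j<-J$ with $\cX^n_j(s)\ge\xi>\cX^n_{j+1}(s)$, and then $\cW(j,s,\xi)\ge e^{-4}$. The $\ell^1$ convergence in Proposition \ref{prop:limit} gives
\[
 \limsup_n\Prob\Big(\min_{i\le-J}\cX^n_i(s)<\xi\Big)\le e^4\sum_{j<-J}p_{s,\xi}(j),
\]
which tends to $0$ as $J\to\infty$. The labels $i\ge J$ are treated in the same way. Together with (a), this shows that the gap probability converges to that of the Pearcey process, which is the stated Fredholm determinant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $X$ have drifts $\pm\kappa$ with $\kappa=\sqrt n/\beta\to0$. By Brownian scaling, jointly in $k$,
\[
 \nu_k\overset d=\beta^{-1}X_k(\beta^2)-2(n+1-2k)\,\beta^{-1}\log\beta .
\]
For $k=n/2+j$ the last term is $o(n^{-1/4})$. We have $x_c=0$ and $L\sim\beta n^{-1/4}$. Moreover
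\[
 \beta^2-t_c=n\big(\kappa^{-2}-\psi'(\kappa)\big)=-n\,\psi'(1+\kappa).
\]
Hence $(\beta^2-t_c)/L^2\to-\pi^2b/6$, and Theorem \ref{main}(a) applies.
\end{proof}

\appendix

\section{Proof of the Whittaker identity}\label{app:A}

For $x,y\in\R^n$ let
\[
 U_c(x,y)=\exp\Big(c(\tr x-\tr y)-\sum_{i\le n}e^{y_i-x_i}-\sum_{i<n}e^{x_{i+1}-y_i}\Big).
\]
Whittaker functions are eigenfunctions of this Baxter operator \cite{GLO,COSZ}:
\begin{equation}\label{bax}
 \int U_c(x,y)\Psi_{-\lambda}(x)\,dx=\Gamma[\lambda-c]\,\Psi_{-\lambda}(y),\qquad
 \int U_c(x,y)\Psi_\lambda(y)\,dy=\Gamma[\lambda-c]\,\Psi_\lambda(x),
\end{equation}
whenever all $\lambda_i>c$. The two relations are exchanged by the reflection symmetry $\Psi_\lambda(x)=\Psi_{-\lambda}(-x_n,\dots,-x_1)$.

\begin{proof}[Proof of Theorem \ref{ident}]
By translation we may take $u=0$; write $W_m=W_m(\cdot\,;0)$. It suffices to treat real parameters, for which all integrands are positive. The general case follows from $|\Psi_\lambda|\le\Psi_{\Re\lambda}$ and analyticity.

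Call the integral $I(\lambda;\mu,\nu)$. We use induction on $n$, the case $n=0$ being trivial. Reflection replaces $(\lambda,\mu,\nu)$ by $(-\lambda,-\nu,-\mu)$ and preserves the identity, so we may assume $m\ge1$. Write $\mu=(\tilde\mu,c)$ and $\lambda=(\tilde\lambda,d)$, and introduce an integral with one coordinate pinned at $0$:
\[
 J=\int_{\R^{m-1}\times\R^{n-m}}\Psi_{-\lambda}(y',0,y'')\,\Psi_{\tilde\mu}(y')\,\Psi_\nu(y'')\,dy'\,dy'' .
\]
For $v=(v',v'')\in\R^{m-1}\times\R^{n-m}$ and $x=(x',x'')\in\R^m\times\R^{n-m}$, the definitions give
\begin{align}
 V_{-d}\big((y',0,y''),v\big)&=U_{-d}(y',v')\,W_{m-1}(v)\,U_d(v'',y''),\label{fac1}\\
 U_c\big(x,(y',0,y'')\big)&=V_c(x',y')\,W_m(x)\,U_c(x'',y'').\label{fac2}
\end{align}
Expand $\Psi_{-\lambda}$ in $J$ by \eqref{giv}, apply \eqref{fac1}, and integrate over $y'$ and $y''$ by \eqref{bax}. This gives
\[
 J=\Gamma[d-\tilde\mu]\,\Gamma[\nu-d]\,I(\tilde\lambda;\tilde\mu,\nu)=\frac{\Gamma[\lambda-\tilde\mu]\,\Gamma[\nu-\lambda]}{\Gamma[\nu-\tilde\mu]},
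\]
by the induction hypothesis. Next integrate \eqref{fac2} against $\Psi_{-\lambda}(x)\Psi_{\tilde\mu}(y')\Psi_\nu(y'')$. On the left, integrate first over $x$ by \eqref{bax}. On the right, integrate first over $y'$ and $y''$ by \eqref{giv} and \eqref{bax}. The result is
\[
 \Gamma[\lambda-c]\,J=\Gamma[\nu-c]\,I(\lambda;\mu,\nu),
\]
which completes the induction.
\end{proof}

\section{Estimates along the contours}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem:F}]
We use \eqref{sums} and \eqref{F} throughout. Note that $L|b|\ge\theta n^{1/4}$ for all $b$. Since $\phi(\zeta)=-\sum_{p\ge3}\zeta^p/p$ and $\sum b^{-3}=0$, we get $F(z/L)\to-z^4/4$ locally uniformly. In the same way,
\begin{equation}\label{small}
 |F(w/L)|\le|w|^4/2\qquad\text{if }|w|\le L\min|b|/2 .
\end{equation}

\emph{Vertical lines.} For real $y$ we have $\Re\phi(\ii y)=\frac12(\log(1+y^2)-y^2)\le-c\min(y^4,y^2)$. Keeping only the terms $b=a_i$ gives
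\[
 \Re F(\ii y/L)\le-c\min(y^4,\sqrt n\,y^2).
\]
Next,
\[
 F'(z)=-z^2\sum_b\frac1{b^2(b-z)}=-z^3\sum_b\frac1{b^3(b-z)} .
\]
If $|\Re z|\le|b|/2$, then $|b-z|\ge\max(|b|/2,|z|)$. Also $t_c/L^2\le2\sqrt n/\theta^2$. So on $|\Re z|\le1$ the derivative of $z\mapsto F(z/L)$ is bounded by $C\min(|z|^3,\sqrt n\,|z|)$. The first inequality of the lemma follows.

\emph{Slanted sides of $\cC_k^\pm$.} Here $\zeta=w/(Lb)=re^{\pm\ii\pi/6}$ with $r$ real, so $\Re\zeta^3=0$ and
\[
 r\frac d{dr}\Re\phi(\zeta)=-\Re\frac{\zeta^3}{1-\zeta}=\frac{r^4}{2|1-\zeta|^2}.
\]
Thus $\Re\phi(\zeta)\ge r^4/(8(1+|r|)^2)$ for every $b$. For $b=a_i$ we have $|r|\le5/\theta$. Summing over these $b$ gives $\Re F(w/L)\ge c|w|^4$.

\emph{Outer sides.} For $b=a_i$ we have $|\zeta|\ge4$ and $\Re\zeta^2\ge|\zeta|^2/2$, so
\[
 \Re\phi(\zeta)\ge\log3-|\zeta|+|\zeta|^2/4>1 .
\]
For the remaining $b$ we have $|\zeta|\le5\kappa/d\le1/4$ and $|\phi(\zeta)|\le|\zeta|^3$. These terms total less than $n/2$ in modulus. Hence $\Re F(w/L)\ge n/2\ge c|w|^4$, because $|w|^4\le2n(5/\theta)^4$.

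\emph{Inner sides.} Here $|w|^4\le2\eta^4k$, and \eqref{small} applies because $\eta\le\theta/4$ and $k\le n$. For any $c_1\le1/2$ we get $\Re F(w/L)\ge-|w|^4/2\ge c_1|w|^4-2\eta^4k$.
\end{proof}

\end{document}
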